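# A Morawetz inequality for focusing equations, stability of multi-solitons, and weak soliton resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Morawetz functionals of focusing Schrödinger and Klein–Gordon equations are monotone up to an error $O(t^{-\kappa})$, with no sign or flatness condition on the nonlinearity. We deduce energy-space stability of separating multi-solitons in three settings: Klein–Gordon in every dimension and for every energy-subcritical power, up to the unstable directions; Schrödinger in every dimension and for every mass-subcritical power, under an explicit condition on the relative speeds; and kinks of general scalar fields. The inequality also applies to large solutions. Every $H^1$-bounded Schrödinger solution has an asymptotic velocity distribution. For $d\ge3$ and intercritical nonlinearities, it scatters outside finitely many rays. This proves the weak soliton resolution conjecture of Hassell, Jia and Wu.

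## 1. Introduction

On $\mathbb R^d$, $d\ge1$, we consider
$$i\partial_tu+\Delta u+f(u)=0,\tag{NLS}$$
$$\partial_t^2u-\Delta u+u-f(u)=0,\qquad u\text{ real}.\tag{KG}$$
Here $f(u)=\mathcal N(|u|)u$ with $\mathcal N$ real, $f$ is $C^1$ in the real sense, and
$$|f'(u)|\le C\big(|u|^{p_0-1}+|u|^{p-1}\big),\qquad 1<p_0\le p<2^*-1.\tag{1}$$
As usual, $2^*=2d/(d-2)$ for $d\ge3$ and $2^*=\infty$ otherwise. Put $F(u)=\int_0^{|u|}f$.

We also consider scalar fields $\partial_t^2u-\Delta u+W'(u)=0$. Equation (KG) is the case $W=u^2/2-F$. Write $U=u$ and $\mathcal H=H^1$ for (NLS), and $U=(u,\partial_tu)$ and $\mathcal H=H^1\times L^2$ otherwise. The norm of $\mathcal H$ is $\|\cdot\|$, and $\langle\cdot,\cdot\rangle$ is the real $L^2$ product.

### Previous results

The energy method for multi-solitons needs the momentum flux between solitons to have a good sign. A focusing power contributes a term $t^{-1}\int|u|^{p+1}$ of the wrong sign, and for low powers small solutions need not disperse. Earlier work avoids this term by hypothesis.

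- Martel, Merle and Tsai [MMT] proved $H^1$ stability for (NLS) with $d\le3$, assuming large relative speeds and a nonlinearity that is flat at zero. Flatness excludes the mass-subcritical pure powers. The problem is described as essentially open in [LW].
- Yuan [Y] proved conditional stability for (KG) with $d=1$ when $uf(u)\le2F(u)$ near zero. This excludes every focusing pure power.
- Dispersive methods give asymptotic stability under spectral conditions; see [P, RSS] for (NLS). Chen and Jendrej [CJ] obtained asymptotic stability and a centre-stable manifold for (KG) with $d=p=3$.
- Particular models have been treated by special methods: cubic (NLS) on the line [KoT], sine-Gordon 2-solitons [MP], and slow $\phi^6$ kink pairs [Mo].

For large solutions, Hassell, Jia and Wu [HJW] conjectured that, for a class of three-dimensional equations (NLS), every solution scatters in $L^2$ outside finitely many arbitrarily thin cones. They proved this assuming that $u$ is small in $L^\infty$ outside such cones. Jia [Ji] proved the corresponding statement, in $H^1$, for bounded solutions when $d\ge5$ and $p=1+4/(d-1)$. That proof uses Tao's compact attractor [T], which is available only for $d\ge5$.

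### Stability of multi-solitons

Fix distinct velocities $v_1,\dots,v_N$ and $\sigma>0$. We consider lines $x_j(t)=x_j+tv_j$ with
$$|x_j(t)-x_k(t)|\ge\sigma t\qquad(t\ge t_0,\ j\ne k).\tag{2}$$
Up to a time translation, this is the separation condition of [CJ]. It contains the ordered configurations of [Y], with $t_0$ the minimal initial gap. Constants never depend on the $x_j$ or on $t_0$.

For $|v|<1$, let $\gamma=(1-|v|^2)^{-1/2}$, and let $Q^v$ be $Q$ contracted by the factor $\gamma$ in the direction $v$. We treat three settings.

**(I) Schrödinger solitons.** Here $f=|u|^{p-1}u$ with $1<p<1+4/d$. Let $Q_j$ be the ground state of $\Delta Q-\omega_jQ+Q^p=0$, where $\omega_j>0$, and put $R_j=e^{i(v_j\cdot x/2+\theta_j)}Q_j(x-y_j)$. We assume
$$|v_j-v_k|^2>4|\omega_j-\omega_k|\qquad(j\ne k).\tag{3}$$

**(II) Klein–Gordon solitons.** Here $f$ is a finite linear combination of powers $|u|^{q-1}u$ with $p_0\le q\le p$. Let $Q>0$ be a radial $H^1$ static solution. We assume that $L=-\Delta+W''(Q)$ has Morse index one and kernel spanned by the $\partial_iQ$. This always holds for $d=1$, and it holds for pure powers in every dimension [Kw, W]. Let $Q_j=\pm Q$, $|v_j|<1$, and
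$$R_j=(Q_j^{v_j},\,-v_j\cdot\nabla Q_j^{v_j})(\cdot-y_j).$$

**(III) Kinks.** Here $d=1$, and $W\ge0$ is smooth with zeros $w_0,\dots,w_N$ at which $W''>0$. We assume that $w_{j-1}\neq w_j$ and that $W>0$ strictly between them. Let $Q_j$ be the static kink from $w_{j-1}$ to $w_j$. Define $R_j$ as in (II), and assume $x_1(t_0)<\dots<x_N(t_0)$. This includes kink–antikink trains of the $\phi^4$ model.

Put $R=\sum R_j$, subtracting the constant $(w_1+\dots+w_{N-1},0)$ in (III). Let $R^0$ be $R$ with $y_j=x_j(t_0)$ and arbitrary phases. Put $\delta=\|U(t_0)-R^0\|$.

**Theorem A.** *In settings (I) and (III) there are $\delta_0,T_0,c,C>0$ with the following property. If $t_0\ge T_0$, (2) holds and $\delta\le\delta_0$, then there are $C^1$ parameters $y_j(t)$, and $\theta_j(t)$ in (I), such that for all $t\ge t_0$,*
$$\|U(t)-R(t)\|+\sum_j\big(|\dot y_j(t)-v_j|+|y_j(t_0)-x_j(t_0)|\big)\le C(\delta+e^{-ct_0}).\tag{4}$$

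In setting (II), call a solution *trapped* if $\delta\le\delta_0$ and, for every $t\ge t_0$, it exists and lies within $\delta_0$ of some $R$ with $|y_j-x_j(t)|\le\sigma t/4$. Section 5 defines an explicit splitting $\mathcal H=\mathcal H_s\oplus\mathcal H_u$ with $\dim\mathcal H_u=N$.

**Theorem B.** *In setting (II) there are $\delta_0,\delta_1,T_0,\beta,c,C>0$ such that the following holds when $t_0\ge T_0$ and (2) holds.*

1. *Every trapped solution satisfies (4).*
2. *For every $\varphi\in\mathcal H_s$ with $\|\varphi\|\le\delta_1$ there is $h\in\mathcal H_u$, with $\|h\|\le C(\|\varphi\|^{1+\beta}+e^{-ct_0})$, such that the solution with $U(t_0)=R^0+\varphi+h$ is trapped.*
3. *If $2p\le2^*$, any two trapped solutions with data $R^0+\varphi+h$ and $R^0+\varphi'+h'$ satisfy $\|h-h'\|\le\|\varphi-\varphi'\|$. Thus the trapped data near $R^0$ form a Lipschitz graph of codimension $N$.*

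Theorem B contains the main theorem of [Y]. Internal modes and resonances are allowed throughout.

### Large solutions

**Theorem C.** *Let $u$ solve (NLS), or solve (KG) with $f=|u|^{p-1}u$, and suppose $\sup_{t\ge0}\|U(t)\|<\infty$. Let $\rho$ be the mass density for (NLS) and the energy density for (KG). Then $\mu_t=t^d\rho(t,tv)\,dv$ converges weakly, as $t\to\infty$, to a finite measure $\mu\ge0$.*

*Moreover, if $y(t)$ is continuous and $\liminf_{t\to\infty}\|u(t)\|_{L^2(B(y(t),1))}>0$, then $y(t)/t$ converges.*

**Theorem D (weak soliton resolution).** *Let $d\ge3$ and $p_0\ge1+4/d$. Let $u$ solve (NLS) with $\sup_{t\ge0}\|u(t)\|_{H^1}<\infty$. Then there are $u_+\in H^1$ and a finite set $\mathcal V\subset\mathbb R^d$ such that, for every $\epsilon>0$,*
$$\lim_{t\to\infty}\|u(t)-e^{it\Delta}u_+\|_{L^2(\{\operatorname{dist}(x/t,\mathcal V)\ge\epsilon\})}=0.$$

The nonlinearities of [HJW] satisfy (1) with $d=p_0=3$, and all their $H^1$ solutions are bounded. So Theorem D proves their conjecture, for all $H^1$ data. It also covers bounded non-radial solutions of the focusing cubic equation in $\mathbb R^3$.

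We do not remove condition (3), which is automatic for equal frequencies. We do not prove asymptotic stability or describe the solution inside the cones of Theorem D.

### Method

All four theorems follow from Theorem 2 below. We measure the momentum flux through a hyperplane that is allowed to jump over concentrations of mass. Its position is chosen by a sup-convolution, which makes every jump favourable. At the chosen position the density is small, so the focusing term becomes integrable in time.

Sup-convolution and the contact-set argument come from viscosity theory [Je]. Convex homogeneous weights, asymptotic velocity and propagation estimates come from linear $N$-body scattering [SS, G, D]. Planar marginals of the mass were used in [PV]. The stability scheme follows [MMT, Y], and Section 7 uses the small-potential viewpoint of [RS, HJW].

We use without proof the local Cauchy theory in $\mathcal H$, the local conservation laws and finite propagation speed (see [Ca, GV]). We also use the standard regularity and exponential decay of ground states, kinks and eigenfunctions.

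## 2. A lemma on divergence-free tensors

Let $T^{\mu\nu}(t,x)$, $0\le\mu,\nu\le d$, be symmetric with $\partial_\nu T^{\mu\nu}=0$. Write $\rho=T^{00}$, $T(\xi,\xi')=T^{\mu\nu}\xi_\mu\xi'_\nu$ and $\partial=(\partial_t,\nabla)$. For a smooth field $X$, bounded with bounded derivatives,
$$\frac d{dt}\int X_\mu T^{\mu0}\,dx=\int T^{\mu\nu}\partial_\nu X_\mu\,dx.\tag{5}$$

Fix a unit vector $n$ and a constant $C_0$. Put $\xi_s=(-s,n)$ and $\xi=\xi_{n\cdot x/t}$. A *weight* on an interval $I=[t_1,t_2]\subset[1,\infty)$ is a smooth function $\Psi\ge0$ on $I\times\mathbb R^d$ such that
$$|\partial^\alpha\Psi|\le C_0t^{-|\alpha|}\quad(|\alpha|\le2),\qquad |n\cdot x|\le C_0t\ \text{ on }\operatorname{supp}\Psi.$$
Let $\Sigma_t$ be the time-$t$ slice of $\operatorname{supp}\Psi$.

**Lemma 1.** *Let $I\subset[1,2]$ and $0<r\le1$. Let $T\in C(I;W^{1,1})$ be symmetric and divergence-free. Assume that*
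$$\int_{\Sigma_t}|T|\le C_0,\qquad m(t,s):=\int_{n\cdot x=st}\Psi\rho\ \ge-\frac{C_0}r .$$
*Then, with $C=C(C_0,d)$,*
$$\iint\Psi\,T(\xi,\xi)\frac{dx\,dt}t\ge-Cr-C\iint_{\{m(t,\,n\cdot x/t)\le1/r\}}\Psi\,T(\xi,\xi)_-\frac{dx\,dt}t.$$

*Proof.* Define
$$A(t,s)=\int(n\cdot x-st)_+\Psi\rho\,dx.$$
Then $|A_s|\le C$ and $A_{ss}=t^2m$. The conservation laws give
$$A_t=\int_{n\cdot x>st}\big[\Psi\,\xi_{s,\mu}+(n\cdot x-st)\partial_\mu\Psi\big]T^{\mu0},\qquad A_{tt}=S+B,$$
where
$$S=\int_{n\cdot x=st}\Psi\,T(\xi_s,\xi_s),\qquad B=\int_{n\cdot x>st}\big[2T(\xi_s,\partial\Psi)+(n\cdot x-st)T^{\mu\nu}\partial_\mu\partial_\nu\Psi\big].$$
These functions are continuous, by the trace theorem in $W^{1,1}$. The formulas show that $A_t(t,\cdot)$ and $B(t,\cdot)$ have total variation at most $C$ on any fixed bounded interval.

For $|s|\le C_0$ put
$$g(t,s)=\max_{y\in\mathbb R}\Big[A(t,y)-\frac{(y-s)^2}{2r}\Big].$$
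Let $y=y(t,s)$ be the largest maximizer, which is a Borel function. The first and second order conditions give
$$s=y-rA_s(t,y),\qquad|y-s|\le Cr,\qquad t^2m(t,y)\le1/r.\tag{6}$$

Fix $s$. The function $g(\cdot,s)$ is a maximum of functions with uniformly bounded second derivatives, so it is semiconvex. At each time $t'$ it is touched from below by $A(\cdot,y(t',s))$ plus a constant. Hence $g_{tt}\ge A_{tt}(t,y(t,s))$ almost everywhere, and the singular part of $g_{tt}$ is nonnegative. Comparing one-sided derivatives at the endpoints, we get
$$\Big[A_t(t,y(t,s))\Big]_{t_1}^{t_2}\ge g_t(t_2-,s)-g_t(t_1+,s)\ge\int_I(S+B)(t,y(t,s))\,dt.$$

Integrate over $|s|\le C_0$. By (6) and the variation bounds, replacing $y(t,s)$ by $s$ in $A_t$ and in $B$ costs $O(r)$. Since $[A_t(t,s)]_{t_1}^{t_2}=\int_I(S+B)(t,s)\,dt$, we obtain
$$\iint S(t,s)\,ds\,dt\ge-\iint S_-(t,y(t,s))\,ds\,dt-Cr.$$

On the set $\{y:t^2m(t,y)\le1/r\}$, the derivative of $y\mapsto y-rA_s(t,y)$ lies in $[0,1+4C_0]$. By (6) and the area formula,
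$$\int S_-(t,y(t,s))\,ds\le C\int_{\{m(t,y)\le1/r\}}S_-(t,y)\,dy.$$
Fubini's theorem completes the proof. ∎

## 3. The Morawetz inequality

For (NLS), conservation of mass and momentum says that the following tensor is divergence-free:
$$\rho=|u|^2,\qquad T^{0k}=2\operatorname{Im}(\bar u\,\partial_ku),\qquad T^{kl}=4\operatorname{Re}(\partial_k\bar u\,\partial_lu)-\delta_{kl}\big(\Delta|u|^2+V(u)\big).$$
Here $V=2\bar uf(u)-4F(u)$. The term $\Delta|u|^2$ is always integrated by parts once.

For the wave equations, let $\mathfrak g=\operatorname{diag}(-1,1,\dots,1)$ and $\Box=\Delta-\partial_t^2$, and put
$$T^{\mu\nu}=\partial^\mu u\,\partial^\nu u-\mathfrak g^{\mu\nu}\big(\tfrac12\partial^\alpha u\,\partial_\alpha u+W(u)\big).$$
Then $\rho$ is the energy density and $T^{0k}=-\partial_tu\,\partial_ku$. By the equation, the bracket equals $\frac14\Box u^2+V(u)$, where $V=W-\frac12uW'$. Thus
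$$T(\xi_s,\xi_s)=\begin{cases}|2i\partial_nu+su|^2-\Delta|u|^2-V(u)&\text{for (NLS)},\\[2pt](\partial_nu+s\partial_tu)^2-(1-s^2)\big(\tfrac14\Box u^2+V(u)\big)&\text{for (KG)}.\end{cases}\tag{7}$$
In both cases $|V(u)|\le C(|u|^{p_0+1}+|u|^{p+1})$. Let $\mathsf e=|u|^2+|\nabla u|^2+|u|^{p+1}$, with $(\partial_tu)^2$ added for (KG).

**Theorem 2.** *Let $\Psi$ be a weight on $I=[t_1,t_2]$. Let $\Omega_t$ be the set of $x$ such that $(t,x)$ is within distance $t^{2/3}$ of $\operatorname{supp}\Psi$. Suppose that $\int_{\Omega_t}\mathsf e\le M\le M_0$ for $t\in I$, and that one of the following holds:*

- *(a) $u$ solves (NLS);*
- *(b) $u$ solves (KG), and $M_0$ is sufficiently small;*
- *(c) $u$ solves (KG) with $f=|u|^{p-1}u$.*

*Then*
$$\int_{t_1}^{t_2}\!\!\int\Psi\,T(\xi,\xi)\frac{dx\,dt}t\ge-CMt_1^{-\kappa},\tag{8}$$
*where $\kappa=\kappa(d,p_0,p)>0$ and $C=C(d,f,C_0,M_0)$.*

In setting (III), the proof of (b) applies unchanged to $u-w_j$, with $p_0=p=2$. Indeed, smallness of $M$ then implies smallness in $L^\infty$.

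*Proof.* By dyadic summation we may assume $I\subset[\tau,2\tau]$. The left side is $O(M)$, so we may also assume that $\tau$ is large.

**Step 1: averaging.** Put $h=\tau^{1/2}$ and $h_0=\tau^{1/4}$. Let $K_h(x)=h^{-d}K(x/h)$, where $K$ is a smooth, radial, nonincreasing probability density, supported in $B(0,1)$ and constant on $B(0,\frac12)$. Thus $K_h$ is an average of normalized indicator functions of balls with radii in $[h/2,h]$.

Let $\sharp$ denote convolution with $K_h$ in space and with a standard mollifier supported in $[-h_0,h_0]$ in time. Let $I'=[t_1+2h_0,t_2-2h_0]$. The coefficient $\Psi\,\xi\otimes\xi/t$ is $O(\tau^{-1})$ and its gradient is $O(\tau^{-2})$. So replacing $(T,I)$ by $(T^\sharp,I')$ in (8) costs $O(Mh/\tau)$. For (NLS), the term $\Delta|u|^2$ contributes $O(M/\tau)$ to each integral.

From now on $t\in I'$ and $x\in\Sigma_t$. Let $\bar{\mathsf e}(t,x)$ be the mean of $\mathsf e$ over $[t-h_0,t+h_0]\times B(x,h)$. For every hyperplane $\mathcal P\subset\mathbb R^d$,
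$$|T^\sharp|\le C\bar{\mathsf e},\qquad\int_{\Sigma_t}\bar{\mathsf e}\le CM,\qquad\int_{\mathcal P\cap\Sigma_t}\bar{\mathsf e}\le CM/h.\tag{9}$$
Average (7) with $s$ fixed, placing one derivative of $\Delta|u|^2$ or $\Box u^2$ on the mollifier. Then set $s=n\cdot x/t$. This gives
$$T^\sharp(\xi,\xi)_-\le C|V(u)|^\sharp+C\tau^{-1/4}\bar{\mathsf e}.\tag{10}$$

**Step 2: $\rho^\sharp$ controls the local mass.** Put $m_h=h^dK_h*|u|^2$ and $\rho_h=h^dK_h*\rho$, with convolution in space only. We claim that
$$\rho^\sharp\ge-C\tau^{-1/4}\bar{\mathsf e},\qquad\sup_{|t'-t|\le h_0}m_h(t',x)\le C\mathcal B,\qquad\text{where }\mathcal B=h^d\rho^\sharp(t,x)_++M\tau^{-1/4}.\tag{11}$$

The continuity equation gives $|\partial_t\rho_h|\le CM/h$. Hence $\rho_h(t',x)\le C\mathcal B$ for $|t'-t|\le2h_0$. In case (a), $\rho_h=m_h$. In case (b), the Sobolev inequality on balls of radius at least one gives $\rho_h\ge c\,m_h$. This proves (11) in both cases.

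In case (c), the equation gives
$$2(p+1)\rho-\Box u^2=(p+3)(\partial_tu)^2+(p-1)(|\nabla u|^2+u^2).$$
Applying $\sharp$ yields the first bound in (11). Applying $h^dK_h*$ yields
$$\partial_t^2m_h\ge(p-1)m_h-C\mathcal B\qquad\text{for }|t'-t|\le2h_0.$$
Since $m_h\le CM$, the maximum principle gives
$$m_h(t',x)\le C\mathcal B+CM\,\frac{\cosh(\sqrt{p-1}\,(t'-t))}{\cosh(2\sqrt{p-1}\,h_0)}.$$
This proves the second bound.

**Step 3: the nonlinear term.** Interpolate between $L^2$ and $L^q$, where $p+1<q<2^*$, and use the Sobolev inequality. We find $\kappa_0\in(0,1]$ such that
$$\int_B|V(u)|\le C\Big(\int_B|u|^2\Big)^{\kappa_0}\int_B\mathsf e$$
for every ball $B$ of radius at least one with $\int_B\mathsf e\le M_0$. Average over the balls that make up $K_h$, using Jensen's inequality, and then average in time. By (11),
$$|V(u)|^\sharp\le C\mathcal B^{\kappa_0}\,\bar{\mathsf e}.\tag{12}$$

**Step 4: conclusion.** By (9) and (11), $\int_{\mathcal P}\Psi(\rho^\sharp)_-\le CM\tau^{-3/4}$ for every hyperplane $\mathcal P$. So Lemma 1 applies to $M^{-1}\tau^dT^\sharp(\tau t,\tau x)$ with $r=\tau^{-1/4}$. It gives
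$$\iint\Psi T^\sharp(\xi,\xi)\frac{dx\,dt}t\ge-CM\tau^{-1/4}-C\iint_{\mathcal E}\Psi T^\sharp(\xi,\xi)_-\frac{dx\,dt}t.$$
Here each time slice of $\mathcal E$ is the union of the hyperplanes $\mathcal P\perp n$ with $\int_{\mathcal P}\Psi\rho^\sharp\le M\tau^{-3/4}$.

Let $G=M^{-1}h^d\Psi(\rho^\sharp)_+$. On each of these hyperplanes, $\int_{\mathcal P}G\le Ch^{d-1}\tau^{-1/4}$. The function $G$ is Lipschitz in $x$ with constant $C/h$, so $\int_{\mathcal P}G\ge ch^{d-1}G(x)^d$ for $x\in\mathcal P$. Therefore $G\le C\tau^{-1/(4d)}$ on $\mathcal E$, and so $\Psi\mathcal B\le C\tau^{-1/(4d)}$ there.

Since $\Psi\le C\Psi^{\kappa_0}$, (10) and (12) give
$$\Psi T^\sharp(\xi,\xi)_-\le C\tau^{-\kappa}\bar{\mathsf e}\quad\text{on }\mathcal E,\qquad\kappa=\frac{\kappa_0}{4d}.$$
Now (8) follows from (9). ∎

## 4. Multipliers for separating solitons

Let $\lambda_j=(\lambda_j^0,\lambda_j')\in\mathbb R\times\mathbb R^d$, put $\ell_j(v)=\lambda_j^0+\lambda_j'\cdot v$, and assume
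$$\ell_j(v_j)>\ell_k(v_j)\qquad(j\ne k).\tag{13}$$
In particular the $\lambda_j'$ are distinct.

**Proposition 3.** *Assume (2) and (13), and let $\eta>0$ be small. There are $c_0,C>0$ such that the following holds for all large $\Lambda$ and $t_0$. The half-line $[t_0,\infty)$ splits into intervals, whose number is bounded in terms of $N$ and $\Lambda$. On each of them there is a smooth field $X$ with two properties.*

1. *$X$ takes values within $\eta$ of the convex hull of the $\lambda_j$, and $X=\lambda_j$ on $B_j(t):=B(x_j(t),c_0t)$.*
2. *Let $t'<t''$ lie in the interval. Suppose that on $[t',t'']$ the integral of $\mathsf e$ outside the half-balls $\frac12B_j(t)$ is at most $M$, with $M$ small. Then*
$$\Big[\int X_\mu T^{\mu0}\,dx\Big]_{t'}^{t''}\ge-C(\Lambda^{-1}+t_0^{-\kappa})M.$$

*In setting (III), $\mathsf e$ is computed from $u-w_j$ in the $j$-th gap.*

*Proof.* **Step 1: a convex function for each cluster.** Let $k$ be an even smooth probability density supported in $[-\eta,\eta]$, with distribution function $\Theta$. Let $s_1,\dots,s_N$ be independent with density $k$. For a nonempty $\mathcal C\subset\{1,\dots,N\}$ put
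$$\phi_{\mathcal C}(v)=\mathbb E\max_{j\in\mathcal C}\big(\ell_j(v)+s_j\big).$$
If $j_*$ is the maximizing index, then
$$(\phi_{\mathcal C}-v\cdot\nabla\phi_{\mathcal C},\ \nabla\phi_{\mathcal C})=\mathbb E\big[\lambda_{j_*}+(s_{j_*},0)\big].\tag{14}$$
This vector is within $\eta$ of the convex hull. By (13), it equals $\lambda_j$ near $v_j$ for $j\in\mathcal C$.

Differentiating $\mathbb P(j_*=j)=\int k(s)\prod_{i\ne j}\Theta(s+\ell_j-\ell_i)\,ds$ gives
$$\nabla^2\phi_{\mathcal C}=\sum_{j<l}w_{jl}\,(\lambda_j'-\lambda_l')^{\otimes2},\qquad w_{jl}=\int k(s)\,k(s+\ell_j-\ell_l)\prod_{i\ne j,l}\Theta(s+\ell_j-\ell_i)\,ds\ge0,$$
with all indices in $\mathcal C$. Each factor is a function of one linear form in $v$, with compactly supported derivative. Also $|\ell_j-\ell_l|\le2\eta$ on $\operatorname{supp}w_{jl}$. Hence $w_{jl}(x/t)$ is a weight for the direction $n$ of $\lambda_j'-\lambda_l'$.

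Choose $x_{\mathcal C}\in\{x_j:j\in\mathcal C\}$ and put $\Phi_{\mathcal C}=t\phi_{\mathcal C}(v)$, where $v=(x-x_{\mathcal C})/t$. Then $\partial\Phi_{\mathcal C}$ is the vector (14), and
$$\partial^2\Phi_{\mathcal C}=\frac1t\sum_{j<l}|\lambda_j'-\lambda_l'|^2\,w_{jl}(v)\ \xi\otimes\xi,\qquad\xi=(-n\cdot v,n).\tag{15}$$

**Step 2: the intervals.** Let $d_{jl}=|x_j-x_l|$. The times lying in some $(d_{jl}/\Lambda,\Lambda d_{jl})$ form at most $N^2$ intervals, of total logarithmic length at most $N^2\log\Lambda$. Cut them into intervals $[t_1,t_2]$ with $t_2\le(1+1/\Lambda)t_1$. On each of these, let the clusters be the singletons, with centres $x_j(t_1)$, and put $\varrho=\sigma t_1/4$.

On each remaining interval $[t_1,t_2]$, every pair satisfies $d_{jl}\le t_1/\Lambda$ or $d_{jl}\ge\Lambda t_2$. The first relation is an equivalence relation. Let the clusters be its classes, with centres $x_{\mathcal C}$, and put $\varrho=\Lambda t_2/4$. For $j\in\mathcal C$ we have $|(x_j(t)-x_{\mathcal C})/t-v_j|\le1/\Lambda$. If $t_2=\infty$ there is only one cluster, and we take $\zeta_{\mathcal C}=1$ below.

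On bounded intervals of either kind, distinct centres are at least $4\varrho$ apart, $\varrho\ge ct_2$, and $(t_2-t_1)/\varrho\le C/\Lambda$. Choose a partition of unity $\zeta_{\mathcal C}(x)\geq 0$ with $|\nabla^i\zeta_{\mathcal C}|\le C\varrho^{-i}$ for $i\le2$, such that $\zeta_{\mathcal C}=1$ within distance $\varrho$ of the centre of $\mathcal C$. Put
$$X=\sum_{\mathcal C}\zeta_{\mathcal C}\,\partial\Phi_{\mathcal C}.$$
Property 1 holds for small $c_0$ and all large $\Lambda$.

Now apply (5). All terms on its right side vanish on the balls $B_j(t)$. The terms containing $\nabla\zeta_{\mathcal C}$ contribute $O(M/\Lambda)$ after time integration. By (15), the others are of the form (8) after a translation in space, with weights that are multiples of $\zeta_{\mathcal C}w_{jl}$. Theorem 2, applied in each gap separately in setting (III), gives property 2. ∎

## 5. Proof of Theorems A and B

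Put $\beta=\min(1,p_0-1)$. Choose
$$\lambda_j=\big(-\tfrac12|v_j|^2-2\omega_j,\ v_j\big)\ \text{ in (I)},\qquad\lambda_j=\gamma_j(-1,v_j)\ \text{ in (II) and (III)}.$$
In (I), condition (13) is exactly (3). In (II) and (III) it reads $\gamma_j\gamma_k(1-v_j\cdot v_k)>1$, which holds for all distinct velocities.

Let $E=\int\big(2|\nabla u|^2-4F(u)\big)$ be the conserved energy in (I), and let $E=0$ otherwise. Define
$$\mathcal F=E-\int X_\mu T^{\mu0},\qquad S_j=E-\int\lambda_{j,\mu}T^{\mu0}.$$
Then $R_j$ is a critical point of $S_j$, and $S_j(R_j)$ does not depend on the parameters. Let $q_j$ be the quadratic part of $S_j$ at $R_j$. Let $\Pi_j$ be the $L^2$ projection onto the span of the derivatives of $R_j$ with respect to its parameters.

### 5.1. One soliton

We need the estimate
$$q_j(z)+C|a_j(z)|^2\ge c\|z-\Pi_jz\|^2\qquad(z\in\mathcal H),\tag{16}$$
for suitable linear maps $a_j$.

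In (I), a Galilean transformation turns $S_j$ into $2\int(|\nabla u|^2+\omega_j|u|^2-2F(u))$. So (16), with $a_j(z)=\langle z,R_j\rangle$, is the coercivity theorem of Weinstein and Kwong [W, Kw].

In (II) and (III), take $y_j=0$ and write $v=v_j$. Then $q_j(z)=\frac{\gamma_j}2\langle H_jz,z\rangle$, where
$$\langle H_jz,z\rangle=\int(z_2+v\cdot\nabla z_1)^2+|\nabla z_1|^2-(v\cdot\nabla z_1)^2+W''(Q_j^v)z_1^2.$$
The last three terms are the form of $-\Delta+W''(Q_j)$ in contracted coordinates. The whole form is coercive up to a compact perturbation. In (III), $Q_j'$ does not vanish, so the form is nonnegative with kernel $\operatorname{ran}\Pi_j$. This gives (16) with $a_j=0$.

In (II), the form has index one and the same kernel. We follow [CM]. The linearized flow in the moving frame is $\dot z=JH_jz$, where $J(z_1,z_2)=(z_2,-z_1)$. Let $LY=-\nu^2Y$ with $\nu>0$. Boosting the solutions $e^{\pm\nu t}Y$ gives exponentially decaying eigenfunctions
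$$JH_jY^\pm=\pm\alpha_jY^\pm,\qquad\alpha_j=\nu/\gamma_j,\qquad Y_1^\pm=e^{\mp\nu\gamma_jv\cdot x}\,Y^v.$$
Put $Z_j^\pm=H_jY^\mp\in H^1\times H^2$. These vectors are orthogonal to $\ker H_j$ and satisfy $\langle JH_jz,Z_j^\pm\rangle=\pm\alpha_j\langle z,Z_j^\pm\rangle$.

Since $J$ is antisymmetric, $\langle H_jY^\pm,Y^\pm\rangle=0$. The vectors $Y^\pm$ are independent modulo the kernel, and a nondegenerate form of index one has no isotropic plane. So the form has signature $(1,1)$ on their span. It is therefore positive, modulo its kernel, on $\{Z_j^+,Z_j^-\}^\perp$. By compactness, (16) holds with $a_j=(a_j^+,a_j^-)$, where $a_j^\pm(z)=\langle z,Z_j^\pm(\cdot-y_j)\rangle$.

We define $\mathcal H_u$ as the span of the $Z_j^+(\cdot-x_j(t_0))$, and $\mathcal H_s$ as its $L^2$-orthogonal complement in $\mathcal H$.

### 5.2. The main estimate

We use the standard modulation [MMT, Y]. While $U$ stays near the family $R$, the implicit function theorem gives locally unique $C^1$ parameters such that
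$$U=R+\varepsilon,\qquad\Pi_j\varepsilon=0\quad\text{for all }j.$$
The norm $\|\varepsilon\|$ is comparable to the distance from $U$ to the family, and $\|\varepsilon(t_0)\|+|y_j(t_0)-x_j(t_0)|\le C\delta$.

Differentiating the orthogonality conditions gives a linear system for $\dot y_j-v_j$, and for $\dot\theta_j-\omega_j+|v_j|^2/4$ in (I). Its matrix is close to a fixed invertible Gram matrix, and its right side is $O(\|\varepsilon\|+e^{-ct})$. Hence
$$|\dot y_j-v_j|\le C(\|\varepsilon\|+e^{-ct}).\tag{17}$$
In particular $|y_j-x_j(t)|\le c_0t/4$ as long as $\varepsilon$ is small. Write $a(t)=(a_j(\varepsilon(t)))_j$.

**Proposition 4.** *There is $\delta_2>0$ such that, if $t_0$ is large and $\bar\varepsilon:=\sup_{[t_0,t_*]}\|\varepsilon\|\le\delta_2$, then*
$$\bar\varepsilon\le C\Big(\delta+e^{-ct_0}+\sup_{[t_0,t_*]}|a|\Big),\tag{18}$$
*with $C$ independent of $t_*$.*

*Proof.* Choose cutoffs with $\sum_{j=0}^N\psi_j^2=1$ and $|\partial^\alpha\psi_j|\le Ct^{-|\alpha|}$. For $j\ge1$, let $\psi_j$ be supported in $B_j(t)$ and equal to one on $\frac12B_j(t)$.

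On $B_j(t)$ we have $X=\lambda_j$, and $R-R_j$ is exponentially small. On $\operatorname{supp}\psi_0$, $R$ is exponentially close to a vacuum, which is $0$ in (I) and (II). Split $\varepsilon=\sum\psi_j^2\varepsilon$ in the linear term of $\mathcal F$ and use $S_j'(R_j)=0$. Taylor expansion then gives
$$\mathcal F=\sum_{j\ge1}S_j(R_j)+\sum_{j\ge0}q_j(\psi_j\varepsilon)+O\big(\|\varepsilon\|^{2+\beta}+t^{-1}\|\varepsilon\|^2+e^{-ct}\big),\tag{19}$$
where $q_0$ is the quadratic part of $\mathcal F$ at the vacuum.

The density of $q_0$ is affine in $X$. At $X=\lambda_j$ it equals
$$\tfrac12|2i\nabla z+v_jz|^2+2\omega_j|z|^2\qquad\text{or}\qquad\tfrac{\gamma_j}2\big(z_2^2+|\nabla z_1|^2+W''z_1^2+2z_2\,v_j\cdot\nabla z_1\big),$$
with $W''$ evaluated at the vacuum. Both are pointwise positive definite. So for small $\eta$, Proposition 3(1) gives $q_0(\psi_0\varepsilon)\ge c\|\psi_0\varepsilon\|^2$. Combining this with (16), we get
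$$c\|\varepsilon\|^2-C|a|^2-Ce^{-ct}\le\mathcal F-\sum S_j(R_j)\le C\|\varepsilon\|^2+Ce^{-ct},$$
with constants independent of $\Lambda$.

Let $I$ be an interval of Proposition 3, intersected with $[t_0,t_*]$, and let $t_1$ be its left endpoint. Property 2 applies with $M=C(\sup_I\|\varepsilon\|^2+e^{-ct_0})$. Therefore
$$\sup_I\|\varepsilon\|^2\le C\Big(\|\varepsilon(t_1)\|^2+\sup_I|a|^2+e^{-ct_0}\Big)+C(\Lambda^{-1}+t_0^{-\kappa})\sup_I\|\varepsilon\|^2.$$
Fix $\Lambda$ large and absorb the last term. Iterating over the boundedly many intervals gives (18). ∎

### 5.3. Proof of Theorem A

In (III) we have $a=0$. So (17), (18) and a continuity argument give (4).

In (I), fix $j$ and replace $\lambda_j^0$ by $\lambda_j^0\mp s$, where $s>0$ is small enough to preserve (13). This adds $\pm s\int|u|^2$ to $S_j$. As in (19), the corresponding functionals satisfy
$$\mathcal F^\pm=\text{const}\pm2s\,a_j+O(\|\varepsilon\|^2+e^{-ct}).$$
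Apply Proposition 3 to each of these $2N$ families, using the smallest $c_0$ throughout. Summing over the intervals gives
$$\pm\big(a_j(t)-a_j(t_0)\big)\le C(\bar\varepsilon^2+e^{-ct_0}).$$
Thus (18) becomes $\bar\varepsilon\le C(\delta+e^{-ct_0}+\bar\varepsilon^2)$. A continuity argument and (17) give (4). ∎

### 5.4. Proof of Theorem B

Pair the equation for $\varepsilon$ with $Z_j^\pm(\cdot-y_j)$. The modulation term $(\dot y_j-v_j)\cdot\nabla R_j$ drops out, because $Z_j^\pm\perp\ker H_j$. Using (17), we obtain
$$|\dot a_j^\pm\mp\alpha_ja_j^\pm|\le C(\|\varepsilon\|^{1+\beta}+e^{-ct}).\tag{20}$$
Integrating the equation for $a^-$ forward in time, we reduce (18) to
$$\bar\varepsilon\le C\big(\delta+e^{-ct_0}+\sup|a^+|\big).\tag{21}$$

**Part 1.** For a trapped solution, $\bar\varepsilon\le C\delta_0$ on $[t_0,\infty)$. Integrating (20) backward from infinity gives
$$\sup|a^+|\le C(\bar\varepsilon^{1+\beta}+e^{-ct_0}).\tag{22}$$
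Together with (21) and (17), this proves (4).

**Part 2.** Take $\delta_1\ll\delta_0$, and then $T_0$ large. Parametrize $h\in\mathcal H_u$ by $\mathbf h=(\langle h,Z_j^+(\cdot-x_j(t_0))\rangle)_j$, and let $|\mathbf h|\le2\delta_1$. Since $Z_j^+\perp\ker H_j$,
$$a^+(t_0)=\mathbf h+O(\delta^2+e^{-ct_0}).\tag{23}$$

Let $t(\mathbf h)\ge t_0$ be the first time at which $|a^+|\ge\delta_1$. Until then, (21) gives $\|\varepsilon\|\le C\delta_1$. So the solution is trapped if $t(\mathbf h)=\infty$.

Suppose that $t(\mathbf h)$ is always finite. By (20), $\frac d{dt}|a^+|^2>0$ when $|a^+|=\delta_1$, so $t(\mathbf h)$ is continuous. The map $\mathbf h\mapsto a^+(t(\mathbf h))$ is then continuous and never zero. On the sphere $|\mathbf h|=2\delta_1$, (23) shows that $t(\mathbf h)=t_0$ and that the map is within $\delta_1$ of the identity. This contradicts Brouwer's theorem. The bound on $h$ follows from (4), (22) and (23).

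**Part 3.** Let $w=U'-U$, and let $y_j$ be the parameters of $U$. We work while $\|w\|\le\delta_3$, where $\delta_0+T_0^{-1}\ll\delta_3$. The symbol $o(\cdot)$ refers to $\delta_3\to0$. Since $2p\le2^*$, the Sobolev inequality gives
$$\|f(u')-f(u)-f'(R)w_1\|_{L^2}=o(\|w\|),$$
where $f'$ is evaluated at the first component of $R$.

Put $z_0=\psi_0w$ and $z_j=(\psi_jw)(\cdot+y_j)$. Up to errors $o(\|w\|)$ in $\mathcal H$, $z_0$ solves the free equation and
$$\dot z_j=JH_jz_j+(\dot y_j-v_j)\cdot\nabla z_j.$$
The Harnack inequality gives $|\nabla Q|\le CQ$, so $\nabla(f'(Q))$ is bounded. Hence $\|z_0\|^2$ and $\langle H_jz_j,z_j\rangle$ have time derivatives $o(\|w\|^2)$. Put $b_j^\pm=\langle z_j,Z_j^\pm\rangle$, and let $\Pi_j$ now be centred at the origin. Since $H_j\Pi_j=0$,
$$\dot b_j^\pm=\pm\alpha_jb_j^\pm+o(\|w\|),\qquad\|\Pi_j\dot z_j\|\le C\|z_j-\Pi_jz_j\|+o(\|w\|).$$

For a fixed large $C_1$ and for $0<\vartheta<1$, define
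$$\mathcal G=\|z_0\|^2+C_1\big(|b^+|^2+|b^-|^2\big)+\sum_j\Big(\langle H_jz_j,z_j\rangle+\vartheta\|\Pi_jz_j\|_{L^2}^2\Big).$$
By (16), $\mathcal G$ controls $\|z_j-\Pi_jz_j\|^2+\vartheta\|\Pi_jz_j\|^2$, and $c\vartheta\|w\|^2\le\mathcal G\le C\|w\|^2$. The derivative of the terms containing $\vartheta$ is at most $C\sqrt\vartheta\,\mathcal G+o(\|w\|^2)$.

Let $\alpha=\min\alpha_j$ and fix $\vartheta$ with $C\sqrt\vartheta\le\alpha/2$. Given $K_0\ge2C_1$, put $\mathcal D=K_0|b^+|^2-\mathcal G$. For small $\delta_3$,
$$\dot{\mathcal D}\ge2\alpha(K_0-C_1)|b^+|^2-\alpha\mathcal G\ge\alpha\mathcal D.$$

Suppose $\mathcal D(t_0)>0$. Then $\|w\|$ reaches $\delta_3$ at some time, and at that time $|b^+|\ge c(\vartheta/K_0)^{1/2}\delta_3$. But both solutions are trapped, so $w=R(y')-R(y)+O(\delta_0)$ with $|y'-y|\le C\delta_3$. Since $Z_j^+\perp\ker H_j$, this gives $|b^+|\le C(\delta_3^2+\delta_0+e^{-ct_0})$. This is a contradiction if $\delta_3$, and then $\delta_0$ and $T_0^{-1}$, are small.

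Hence $\mathcal D(t_0)\le0$. For large $K_0$,
$$\|h-h'\|\le C|b^+(t_0)|+o(\|w(t_0)\|)\le\tfrac12\|w(t_0)\|\le\tfrac12\big(\|h-h'\|+\|\varphi-\varphi'\|\big).\qquad∎$$

## 6. Proof of Theorem C

Let $a:\mathbb R\to\mathbb R$ satisfy $a''\in C_c^\infty$. Put $\Phi=t\,a(n\cdot x/t)$ and $\mathcal M_a(t)=\int\partial_\mu\Phi\,T^{\mu0}$. This function is bounded, and (5) gives
$$\mathcal M_a'(t)=\frac1t\int a''(n\cdot x/t)\,T(\xi,\xi)\,dx.\tag{24}$$
If $a''\ge0$, Theorem 2 gives $\mathcal M_a(t_2)\ge\mathcal M_a(t_1)-Ct_1^{-\kappa}$ for all $t_2\ge t_1$. Therefore $\mathcal M_a(t)$ converges.

Every $a\in C_c^\infty$ is a difference of two such convex functions. For $a\in C_c^\infty$ we also have $\mathcal M_a=\frac d{dt}\big(t\int a(n\cdot v)\,d\mu_t\big)$. Hence $\int a(n\cdot v)\,d\mu_t$ converges.

The measures $\mu_t$ have bounded total variation, and they are tight. For (NLS), the continuity equation gives
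$$\int_{|x|>2\Lambda t}\rho(t)\le\int_{|x|>\Lambda t}\rho(0)+C/\Lambda.$$
For (KG), finite propagation speed and the energy bound for small data give $\int_{|x|>2t}\mathsf e\to0$. It follows that the Fourier transforms of $\mu_t$ converge pointwise. So $\mu_t$ converges weakly to a finite measure $\mu$.

Since $U$ is bounded, (11) holds at every $x$, with $\tau=t$ large. Replacing $\rho$ by $\rho^\sharp$ does not change the weak limit, by the continuity equation. The first bound in (11) gives $\int(\rho^\sharp)_-\to0$. Hence $\mu\ge0$.

Suppose that $\int_{B(y(t),1)}|u|^2\ge m>0$ for large $t$. By the tightness bounds, $y(t)/t$ is bounded. The second bound in (11) gives $h^d\rho^\sharp\ge cm$ on $B(y(t),h/4)$. So every limit point $v$ of $y(t)/t$ satisfies $\mu(\{v\})\ge c'm$. The set of limit points is therefore finite. It is also connected, so it is a single point. ∎

## 7. Proof of Theorem D

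Put $P=-2i\nabla$ and $D=P-x/t=e^{i|x|^2/4t}Pe^{-i|x|^2/4t}$. A function of $v$ is evaluated at $x/t$ unless stated otherwise. Direct computation gives
$$(i\partial_t+\Delta)(au)=a\,(i\partial_t+\Delta)u+\frac it\nabla a\cdot Du+\frac{\Delta a}{t^2}u.\tag{25}$$
Let $2_*=2d/(d+2)$. We use the endpoint Strichartz estimate [KT]: on any interval containing $t'$,
$$\|z\|_{L^\infty L^2\cap L^2L^{2^*}}\le C\|z(t')\|_2+C\|(i\partial_t+\Delta)z\|_{L^1L^2+L^2L^{2_*}}.$$

Let $\mathcal W=|u|^{p_0-1}+|u|^{p-1}$. We have $2\le(p_0-1)d/2\le(p-1)d/2<2^*$. So $\|\mathcal W\|_{d/2}$ is bounded, and by interpolation it is small on any set where $u$ has small mass. Fix a small $\eta>0$, depending only on $d$ and $f$. Choose $m>0$ such that
$$\int_A|u|^2\le m\quad\Longrightarrow\quad\|\mathcal W\|_{L^{d/2}(A)}\le\eta.$$

With $\mu$ from Theorem C, let $\mathcal V=\{v:\mu(\{v\})\ge m\}$. This set is finite. Fix $v_0\notin\mathcal V$, write $B_s=B(v_0,s)$, and choose $r>0$ with $\mu(\overline{B_{5r}})<m$. For some $T_1$,
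$$\|\mathcal W(t)\|_{L^{d/2}(tB_{5r})}\le\eta\qquad(t\ge T_1).\tag{26}$$
Below, $t\ge T_1$. Constants may depend on $r$, except those multiplying $\eta$.

**Step 1: a propagation estimate.** Let $\chi_2\in C_c^\infty(B_{5r})$ equal one on $B_{4r}$. Choose a convex $a$ with $a''\in C_c^\infty$ and $a''(n\cdot v)\ge\chi_2(v)^2$. Apply Theorem 2 to the weight $a''(n\cdot x/t)-\chi_2^2$, and use (24) and the boundedness of $\mathcal M_a$. This bounds $\iint\chi_2^2\,T(\xi,\xi)\,dx\,dt/t$ from above. Summing over the coordinate directions and using (7), we get
$$\int_{T_1}^{t_2}\!\!\int\chi_2^2\big(|Du|^2-d\cdot V(u)\big)\frac{dx\,dt}t\le C\qquad\text{for all }t_2.$$
By (26) and the Sobolev inequality for $e^{-i|x|^2/4t}\chi_2u$,
$$\int\chi_2^2|V(u)|\le C\eta\|\chi_2u\|_{2^*}^2\le C\eta\|\chi_2Du\|_2^2+Ct^{-2}.$$
Thus, with $I_k=[2^k,2^{k+1}]$,
$$\varrho(t):=\|\chi_2Du\|_2+t^{-1/2},\qquad\varrho_k^2:=\int_{I_k}\varrho^2\frac{dt}t,\qquad\sum_k\varrho_k^2<\infty.\tag{27}$$

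**Step 2: Galilean differences.** Let $\chi\in C_c^\infty(B_{4r})$ equal one on $B_{3r}$, and put $\tilde u=\chi u$. By (25),
$$(i\partial_t+\Delta)\tilde u=-\chi f(u)+g,\qquad\|g\|_2\le C\varrho/t,$$
and $g$ is supported where $3r\le|x/t-v_0|\le4r$. For $b\in\mathbb R^d$ define
$$\Gamma_b\phi(x)=\phi(x+b)-e^{ib\cdot x/2t}\phi(x).$$
Conjugating by $e^{i|x|^2/4t}$ gives
$$\|\Gamma_b\tilde u\|_2\le|b|\,\|D\tilde u\|_2+C|b|^2/t\le C\langle b\rangle^2\varrho.$$
By (25) with $a=e^{ib\cdot v/2}$,
$$(i\partial_t+\Delta)\Gamma_b\tilde u=-\Gamma_b(\chi f(u))+O_{L^2}\big(\langle b\rangle^2\varrho/t\big).$$

Let a subscript $b$ on a function denote translation by $b$ in $x$. Gauge invariance and (1) give
$$|\Gamma_b(\chi f(u))|\le C(\mathcal W+\mathcal W_b)\big(|\Gamma_b\tilde u|+|\chi_b-\chi|\,|u_b|\big).$$
For $|b|\le rt$, (26) therefore implies
$$\|\Gamma_b(\chi f(u))\|_{2_*}\le C\eta\|\Gamma_b\tilde u\|_{2^*}+C|b|/t.$$
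This also holds for $|b|>rt$, because $\|f(u)\|_{2_*}$ is bounded.

Apply the Strichartz estimate on $I_k$, starting from a time at which $\varrho\le C\varrho_k$, and absorb the term containing $\eta$. We obtain
$$\|\Gamma_b\tilde u\|_{(L^\infty L^2\cap L^2L^{2^*})(I_k)}+\|\Gamma_b(\chi f(u))\|_{L^2(I_k;L^{2_*})}\le C\langle b\rangle^2\varrho_k.\tag{28}$$

**Step 3: a linear equation.** Let $\chi_0\in C_c^\infty(B_r)$ be real. Write $\chi_0(v)=\int k_0(b)e^{ib\cdot v/2}\,db$ with $k_0$ a Schwartz function. Then
$$\chi_0(P)-\chi_0(x/t)=\int k_0(b)\,\Gamma_b\,db.$$
Put $w=\chi_0(P)\tilde u$. By (27) and (28),
$$\|w-\chi_0u\|_2\to0,\qquad w-\chi_0u\in L^2L^{2^*},\qquad\chi_0(P)(\chi f(u))-\chi_0f(u)\in L^2L^{2_*}.\tag{29}$$
Define the real potential $\mathcal U=\mathcal N(|u|)\mathbf 1_{tB_{5r}}$. It satisfies $\|\mathcal U\|_{L^\infty L^{d/2}}\le C\eta$ and $\chi_0f(u)=\mathcal U\chi_0u$. Hence
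$$(i\partial_t+\Delta+\mathcal U)w=G+\chi_0(P)g,\qquad G\in L^2L^{2_*}.\tag{30}$$

By the Strichartz estimate and a contraction argument, $(i\partial_t+\Delta+\mathcal U)z=0$ defines a unitary flow $\mathcal S(t)$ on $L^2$, with $\mathcal S(T_1)=1$. Its solutions satisfy $\|z\|_{L^2L^{2^*}}\le C\|z\|_2$ and scatter in $L^2$.

**Step 4: duality.** Let $z$ be such a solution with $\|z\|_2=1$, and put $z_0=\chi_0(P)z$. Let $\chi_1$ be smooth, radial about $v_0$, supported in $\{2r\le|v-v_0|\le5r\}$, and equal to one on $\{3r\le|v-v_0|\le4r\}$. Choose a bounded function $a$ with $\nabla a=-\chi_1^2\,(v-v_0)/|v-v_0|$. Then
$$\frac d{dt}\int a|z_0|^2=\frac1t\operatorname{Re}\int\bar z_0\,\nabla a\cdot Dz_0+O(\|z\|_{2^*}^2).$$

We have $\chi_1z_0=\chi_0(P)(\chi_1z)+O_{H^1}(1/t)$, so $\|(P-v_0)\chi_1z_0\|_2\le r\|\chi_1z_0\|_2+C/t$. Writing $D=(P-v_0)-(x/t-v_0)$, we find
$$\operatorname{Re}\int\bar z_0\,\nabla a\cdot Dz_0\ge(2r-r)\|\chi_1z_0\|_2^2-C/t.$$
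It follows that $\int_{T_1}^\infty\|\chi_1z_0\|_2^2\,dt/t\le C$.

Since $g=\chi_1g$, equation (30) now gives
$$\Big|\big[\langle w,z\rangle\big]_{t'}^{t''}\Big|\le C\|G\|_{L^2([t',\infty);L^{2_*})}+C\Big(\int_{t'}^\infty\varrho^2\frac{dt}t\Big)^{1/2}.$$
The right side tends to zero as $t'\to\infty$, uniformly in $z$. So $\mathcal S(t)^{-1}w(t)$ converges in $L^2$. Hence $\|w(t)-e^{it\Delta}w_+\|_2\to0$ for some $w_+\in L^2$.

**Step 5: identification of the limit.** Fix, once and for all, a weak limit point $u_+\in H^1$ of $e^{-it\Delta}u(t)$ as $t\to\infty$. For $a\in C_c^\infty$ and $\phi\in L^2$, the free flow satisfies
$$\|(a(x/t)-a(P))e^{it\Delta}\phi\|_2\to0.$$
Pairing $w$ with $e^{it\Delta}\phi$ along the chosen sequence of times gives $w_+=\chi_0(P)u_+$. By (29),
$$\|\chi_0(x/t)\,(u(t)-e^{it\Delta}u_+)\|_2\to0.$$
A finite partition of unity gives convergence on every compact set of velocities disjoint from $\mathcal V$. Tightness of $\mu_t$, and of the corresponding measures for $e^{it\Delta}u_+$, handles large velocities. ∎
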